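\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\um}{\underline{m}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The doubling constant in periodic homogenization]{The doubling constant in periodic elliptic homogenization and its dependence on the Lipschitz constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth of the best constant $D(N)$ in the uniform doubling inequality for elliptic equations with rapidly oscillating periodic coefficients, where $N$ is the initial doubling ratio. In dimensions $d\ge3$, for coefficients with Lipschitz constant $\gamma\ge1$, the quantity $\ln\ln D(N)$ is comparable to $\gamma\ln N$ for large $N$. The same is true of the logarithm of the maximal vanishing order. The lower bounds are attained by a single real-analytic matrix. Growth of the form $\exp(N^\alpha)$ occurs even for real-analytic matrices arbitrarily $C^1$-close to the identity. In dimension two, $D(N)$ is polynomial.
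\end{abstract}

\maketitle

\section{Introduction}

This paper studies the size of the constant in the doubling inequality for the operators
\[
\cL_\e=-\nabla\cdot\big(A(x/\e)\nabla\big),\qquad \e>0,
\]
in $\R^d$, $d\ge2$. The real symmetric matrix $A$ is subject to three conditions, in which $0<\Lambda<1$ and $\gamma>0$.
\begin{itemize}
\item Ellipticity:
\begin{equation}\label{ell}
\Lambda I\le A(y)\le I\quad\text{for }y\in\R^d.
\end{equation}
\item Periodicity:
\begin{equation}\label{per}
A(y+z)=A(y)\quad\text{for }y\in\R^d,\ z\in\Z^d.
\end{equation}
\item Lipschitz continuity:
\begin{equation}\label{lip}
|A(x)-A(y)|\le\gamma|x-y|\quad\text{for }x,y\in\R^d.
\end{equation}
\end{itemize}
Fix $\theta\in(0,1)$, and consider weak solutions of $\cL_\e(u_\e)=0$ in $B_1$ with
\begin{equation}\label{hyp}
\int_{B_1}u_\e^2\le N\int_{B_\theta}u_\e^2 .
\end{equation}
Let $D(N)$ be the least number such that, for all such $A$, $\e$ and $u_\e$,
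\begin{equation}\label{concl}
\int_{B_r}u_\e^2\le D(N)\int_{B_{\theta r}}u_\e^2\qquad\text{for }0<r\le1 .
\end{equation}

The earlier results concern suitable small values of $\theta$. Lin and Shen \cite{LS} showed by compactness that $D(N)$ is finite. Kenig, Zhu and Zhuge \cite[Theorem 1.1]{KZZ} obtained the bounds $\exp(\exp(CN^\tau))$ for $d\ge3$ and any $\tau>0$, and $\exp(C(\ln N)^2)$ for $d=2$. With applications to spectral theory in mind, they expressed the hope that $D(N)\le N^{C(\ln\ln N)^p}$ for some $p$. Armstrong, Kuusi and Smart \cite{AKS2} then proved \eqref{concl} with the constant $N^{C\ln\ln N}$ for $r\ge C\e\ln N$, and deduced the bound $\exp(N^{C\ln\ln N})$ at all scales. They observed that the scale $\e\ln N$ is optimal for H\"older coefficients, by an example of Filonov \cite{F}, and asked what happens below it for Lipschitz coefficients.

Our main result identifies the growth of $D(N)$ in terms of both $N$ and $\gamma$.

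\begin{theorem}\label{main}
There are $c,C>0$, depending only on $d$, $\Lambda$ and $\theta$, with the following properties.
\begin{itemize}
\item[(i)] Let $d\ge3$. For every $\gamma>0$ there is $\alpha>0$ such that, for all large $N$,
\begin{equation}\label{two}
\exp(N^\alpha)\le D(N)\le\exp(N^{C\gamma}).
\end{equation}
If $\gamma\ge1$, one can take $\alpha=c\gamma$. The lower bound is attained by one real-analytic matrix $A$, independent of $N$. For this matrix and every large $N$, there are also $\e>0$ and a nonzero solution satisfying \eqref{hyp} that vanishes at the origin to order at least $N^\alpha$.
\item[(ii)] Let $d=2$. Then $D(N)\le N^C$ for $N\ge2$, and only \eqref{ell} is needed.
\end{itemize}
\end{theorem}

Thus the estimate hoped for in \cite{KZZ} fails in every dimension $d\ge3$, however close $\Lambda$ is to $1$ and however small $\gamma$ is. Analyticity of the coefficients does not restore it. Since \eqref{concl} bounds the vanishing order by $C\ln D(N)$, the maximal vanishing order lies between $N^{c\gamma}$ and $N^{C\gamma}$ when $\gamma\ge1$. In our examples $\e\simeq1/\ln N$, and the doubling ratio jumps from at most $N$ to at least $\exp(N^\alpha)$ between $r=1$ and $r=\theta$. Hence the minimal scale of \cite{AKS2} is optimal for analytic coefficients as well. We do not determine the order of the exponent as $\gamma\to0$, nor whether a better bound holds under the extra assumption $\e\ln N\to0$.

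The substance of the theorem is the lower bound. The upper bound in (i) comes from the argument indicated in \cite{AKS2}, with the constants tracked. Part (ii) adds quasisymmetry to the method of \cite{AE} used in \cite{KZZ}. The lower bound rests on the following construction.

\begin{theorem}\label{entire}
Let $d\ge3$, $0<\Lambda<1$ and $\gamma>0$. There are a real-analytic $A$ satisfying \eqref{ell}--\eqref{lip}, positive numbers $\kappa,\omega,c_0$, and a nonzero real solution of $\cL_1(u)=0$ in $\R^d$, such that
\begin{equation}\label{decay}
|u(x)|\le \exp\big(\kappa x_2-c_0e^{\omega x_3}\big)\qquad\text{for }x\in\R^d.
\end{equation}
If $\gamma\ge1$, then $\kappa\le C$ and $\omega\ge c\gamma$, where $c,C>0$ depend only on $\Lambda$.
\end{theorem}

Fast decay is produced by passing repeatedly from one separated solution to another, an idea that goes back to Pli\'s \cite{P}, Miller \cite{Mi} and Meshkov \cite{Me}. Krymskii, Logunov and Pagano \cite{KLP} showed that alternating between two transversal directions gives double exponential decay with uniformly Lipschitz coefficients; see also \cite{DJ}. We use their mechanism. In those constructions the coefficients are adapted to each transition separately, and are not periodic in the direction of decay. Here all the transitions must share one period cell, so each of them disturbs all the others. We deal with this in three steps.

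\begin{itemize}
\item Step 1. We glue separated solutions of $\partial_t^2+\partial_1^2+b(t)\partial_2^2$, and remove the errors with a small periodic potential. This reduces the problem to a family of linear ODEs with a common control.
\item Step 2. The ODEs impose moment conditions on the control. The growth in $x_2$ gives competing conditions different frequencies of oscillation in $t$, and this makes them independent. At high frequencies the estimates involve only the first derivative of $b$.
\item Step 3. We add to $b$ an oscillation with tiny amplitude and slope comparable to $\gamma$. Low frequencies hardly see it, so $\kappa$ is unchanged. High frequencies use it to grow at a rate comparable to $\gamma$.
\end{itemize}

Section 2 contains the upper bounds. Step 1 is carried out in Section 3, Step 2 in Sections 4 and 5, and Step 3 in Section 6, where Theorem \ref{entire} is proved. Section 7 completes the proof of Theorem \ref{main}. The positive constants $c,C$ may change between occurrences, and $X\simeq Y$ means $cY\le X\le CY$.

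\section{Upper bounds}

In this section constants depend only on $d,\Lambda,\theta$, and $\norm u_E$ is the $L^2(E)$ norm. We begin with a version of \cite[Lemma 3.2]{KZZ}.

\begin{lemma}\label{small}
Suppose $\cL_\e(u)=0$ in $B_R$ and $\norm u_{B_R}\le M\norm u_{B_{\theta R}}$, with $M\ge2$. Then
\[
\norm u_{B_r}\le M^{\exp(C(1+\gamma R/\e))}\norm u_{B_{\theta r}}\qquad\text{for }0<r\le R.
\]
\end{lemma}

\begin{proof}
Normalize so that $R=1$ and $\norm u_{B_1}=1$. Put $s=\theta(1-\theta)/(8(1+\gamma/\e))$. On balls of radius at most $4s/\theta$ the rescaled coefficients have Lipschitz constant at most $1$. The classical three-ball and doubling inequalities \cite{GL} therefore hold there with uniform constants. The first gives $\norm u_{B_s(y')}\le C\norm u_{B_s(y)}^c$ for $y,y'\in B_\theta$ with $|y-y'|\le s$. Some $y\in B_\theta$ has $\norm u_{B_s(y)}\ge cs^{d/2}/M$. Joining $y$ to the origin in at most $C/s$ steps, we get $\norm u_{B_s}\ge M^{-\exp(C/s)}$. This proves the claim for $\theta r\ge s$. For smaller $r$, the doubling inequality bounds $\norm u_{B_r}/\norm u_{B_{\theta r}}$ by $C\norm u_{B_s}^{-C}$.
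\end{proof}

We use two large-scale results, which require only \eqref{ell} and \eqref{per}. By \cite[Theorem 1.4]{AKS1}, in the form given in \cite[Theorem 4.1]{KZZ}, there is $\theta_0\in(0,1/2]$ such that solutions in any ball of radius $r\ge C\e$ satisfy
\begin{equation}\label{aks1}
\norm u_{B_{\theta_0r}}\le C\norm u_{B_{\theta_0^2r}}^{1/4}\norm u_{B_r}^{3/4}+Ce^{-cr/\e}\norm u_{B_r}.
\end{equation}
By \cite[Theorem 1.1]{AKS2}, after comparing ellipsoids with balls, there is $\theta_1\in(0,1/2)$ with the following property. If $u$ is a solution in $B_1$ and $\norm u_{B_1}\le M\norm u_{B_{\theta_1}}$, with $M\ge5$, then
\begin{equation}\label{aks2}
\norm u_{B_{2r}}\le M^{C\ln\ln M}\norm u_{B_r}\qquad\text{for }C\e\ln M\le r\le\theta_1 .
\end{equation}

\begin{proof}[Proof of the upper bound in \eqref{two}]
If $\e\ln N\ge c$, apply Lemma \ref{small} with $R=1$. Otherwise normalize $\norm{u_\e}_{B_1}=1$. Applying \eqref{aks1} along a chain of boundedly many balls gives $\norm{u_\e}_{B_{\theta_1}}\ge N^{-C}$; the error terms are absorbed when $c$ is small. Then \eqref{aks2} gives \eqref{concl} with the constant $N^{C\ln\ln N}$ for $R\le r\le1$, where $R=\min\{1,C\e\ln N\}$. Lemma \ref{small} in $B_R$ yields $\ln D(N)\le CN^{C\gamma}\ln N\ln\ln N$, which suffices for large $N$.
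\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,(ii)]
Let $\theta'=(1+\theta)/2$. On $B_{\theta'}$ we have $u_\e=h\circ\chi$. Here $h$ is harmonic in $B_1$, and $\chi:B_{\theta'}\to B_1$ is a quasiconformal homeomorphism with $\chi(0)=0$ and distortion controlled by $\Lambda$ \cite{AE}. By reflection $\chi$ extends to the plane, so it is quasisymmetric \cite[Chapter 3]{AIM}. In particular $\chi(B_\theta)\subset B_{1-c}$. By \eqref{hyp} and local boundedness, $\sup_{B_1}|h|\le CN^{1/2}\sup_{B_{1-c}}|h|$. Since $h$ is harmonic, it follows that $\sup_{B_s}|h|\le N^C\sup_{B_{s/2}}|h|$ for $0<s\le1$.

For $r\le\theta'$ put $s=\sup_{B_r}|\chi|$. Quasisymmetry gives $B_{cs}\subset\chi(B_{\theta r/2})$. Hence $\sup_{B_r}|u_\e|\le N^C\sup_{B_{\theta r/2}}|u_\e|$, and local boundedness gives \eqref{concl} with the constant $N^C$. For $r>\theta'$, combine \eqref{hyp} with the case $r=\theta$.
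\end{proof}

\section{Gluing separated solutions}

In this section we reduce the construction to a linear problem. Points of $\R^3$ are written $(x,t)$ with $x\in\R^2$. Fix integers $K\ge4$ and $H\ge1$, and put $\M=\Z\times H^{-1}\Z$. Let $T$ be a positive multiple of $H$, and let $b:\R\to[1/2,2]$ be real-analytic and $2\pi$-periodic. Set
\[
L_b=\partial_t^2+\partial_1^2+b(t)\partial_2^2,\qquad Q(\zeta)=\zeta_1^2+b(t)\zeta_2^2 .
\]
Then $e^{iT\zeta\cdot x}f(t)$ is annihilated by $L_b$ exactly when
\begin{equation}\label{ode}
f''=T^2Q(\zeta)f .
\end{equation}
We use only the frequencies $\zeta=(j,l-iK)$ with $(j,l)\in\M$. If $r^2=Q(\zeta)$ and $\lambda=\re r\ne0$, then $\im r=-bKl/\lambda$, and the real part of $r^2=Q(\zeta)$ becomes
\begin{equation}\label{ellipse}
\frac{j^2}{\lambda^2+bK^2}+\frac{bl^2}{\lambda^2}=1 .
\end{equation}
It follows that $|\im r|\le2K$. For large $|\zeta|$ we have $|\re r|\simeq|r|\simeq|\zeta|$.

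Suppose $r$ is a continuous nonvanishing root of $Q(\zeta)$ on an interval of length at most $\pi$, and $\re r$ does not change sign. Let $e_r$ be a nonzero solution of \eqref{ode} with $e_r'=Tre_r$ at the left endpoint if $\re r\ge0$, and at the right endpoint otherwise. Make the Liouville--Green substitution
\[
e_r=r^{-1/2}e^{T\int r}(U_++U_-),\qquad e_r'=Tr^{1/2}e^{T\int r}(U_+-U_-).
\]
It gives $U_+'=\frac{r'}{2r}U_-$ and $U_-'+2TrU_-=\frac{r'}{2r}U_+$, with initial values $(1,0)$ after normalization. By Duhamel's formula, if $Z=T\inf|\re r|$ is large, then
\begin{equation}\label{wkb}
e_r=r^{-1/2}e^{T\int r}\big(1+O(Z^{-1})\big),\qquad e_r'=Tre_r\big(1+O(Z^{-1})\big).
\end{equation}
The constants depend only on $\sup|r'/r|$. In particular they do not involve $b''$.

A \emph{chain} consists of $b$, $T$ and the following data, indexed by the \emph{modes} $n\in\Z$.
\begin{itemize}
\item Increasing times $t_n$, tending to $\pm\infty$, and widths $\eta_n>0$. The intervals $O_n=[t_n-2\eta_n,t_n+2\eta_n]$ are disjoint, and $I_n=[t_{n-1}-2\eta_{n-1},t_n+2\eta_n]$ has length at most $\pi$.
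\item Numbers $k_n\ge1$, with $k_0=K$. For even $n$, $k_n\in\Z$ and $\zeta_n=(k_n,-iK)$. For odd $n$, $k_n\in H^{-1}\Z$ and $\zeta_n=(0,k_n-iK)$. We require $k_n^2>bK^2$ for even $n\ne0$. For $n\ne0$, $p_n$ is the root of $Q(\zeta_n)$ whose real part $\lambda_n$ has the sign of $n$. Thus
\begin{equation}\label{rates}
\lambda_n^2=k_n^2-bK^2\quad(n\text{ even}),\qquad \lambda_n^2=bk_n^2\quad(n\text{ odd}).
\end{equation}
\item Solutions $f_n$ of \eqref{ode} on $I_n$ with $\zeta=\zeta_n$. They have no zeros, are positive for even $n$, and satisfy $|f_n(t_n)|=|f_{n+1}(t_n)|$. For $n\ne0$, $f_n$ is a multiple of $e_{-p_n}$.
\end{itemize}
Put $v_n=e^{iT\zeta_n\cdot x}f_n$. For $m\in\M$ and $z=z(t)$ we have $L_b(v_ne^{iTm\cdot x}z)=v_ne^{iTm\cdot x}P_{n,m}z$, where
\[
P_{n,m}z=z''+2\frac{f_n'}{f_n}z'-T^2\big(Q(\zeta_n+m)-Q(\zeta_n)\big)z .
\]
Let $[z]_n=k_n^{7/8}\sup_{I_n}|z|+k_n^{-1}\sup_{I_n}|z'|$. We write $\norm\cdot_1$ for the $L^1$ norm on $I_n$ or on a period. The chain is \emph{solvable with constant} $B\ge1$ if the following two statements hold.
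\begin{itemize}
\item[(S1)] For $n\ne0$, the equation $P_{n,0}z=F$ has a solution, linear in $F\in L^1(I_n)$, with $[z]_n\le B\norm F_1$.
\item[(S2)] For each $m\in\M\setminus\{0\}$, the equations
\[
P_{n,m}z_n^++q=F_n^+,\qquad P_{n,-m}z_n^-+\bar q=F_n^-\qquad\text{on }I_n,\quad n\in\Z,
\]
have a solution $(q,(z_n^\pm))$, real-linear in the data, with
\[
\norm q_1+\sup_{n,\pm}\,[z_n^\pm]_n\le B\sup_{n,\pm}k_n^{7/8}\norm{F_n^\pm}_1 .
\]
Here $q$ is a trigonometric polynomial in $t$ of degree at most $C'|m|$, for some $C'$ independent of $m$ and of the data.
\end{itemize}

Choose $\chi_n\in C_c^\infty(I_n;[0,1])$ equal to $1$ on $[t_{n-1}-\eta_{n-1},t_n+\eta_n]$, by rescaling a fixed cutoff at each end. For $0<a\le1$, the gluing error is measured by
\[
\cE=\sum_{|n-n'|=1}k_{n'}e^{a|\zeta_n-\zeta_{n'}|}\int_{I_n\cap I_{n'}}\big(|\chi_n'|+|\chi_n''|\big)\frac{k_n|f_n|+|f_n'|}{|f_{n'}|}\,dt .
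\]

\begin{lemma}\label{glue}
There are $c,C>0$, depending only on $K$, with the following property. Suppose a chain is solvable with constant $B$, and $B^2\cE\le c$ for some $a\in(0,1]$. Then there are real-valued, real-analytic, $2\pi\Z^3$-periodic functions $V$ and $h$, and a function
\[
W=\re\sum_n\chi_nv_n(1+z_n),\qquad |z_n(x,t)|\le\tfrac12,
\]
such that $(L_b+V)W=(L_b+V)h=0$ in $\R^3$ and $\norm{h-1}_{C^1}\le CB\cE$.
\end{lemma}

\begin{proof}
We expand functions as $z(x,t)=\sum_{m\in\M}\hat z(m,t)e^{iTm\cdot x}$. For a periodic function $q$ and families $z=(z_n)$ and $F=(F_n)$, put
\begin{gather*}
\norm q=\sum_me^{a|m|}\norm{\hat q(m)}_1,\qquad \norm z=\sum_me^{a|m|}\sup_n\,[\hat z_n(m)]_n,\\
\norm F=\sup_n\norm{\hat F_n(0)}_1+\sum_{m\ne0}e^{a|m|}\sup_nk_n^{7/8}\norm{\hat F_n(m)}_1 .
\end{gather*}
Let $m^*=(-2K,0)$, so that $\bar v_0=v_0e^{iTm^*\cdot x}$. Given $F$, add the conjugate of $\hat F_0(0)$ to $\hat F_0(m^*)$ and replace $\hat F_0(0)$ by zero. This does not change $\re(v_0F_0)$. Now set $\hat q(0)=\hat z_0(0)=0$, use (S1) for $m=0$, and use (S2) once for each pair $\pm m$. We obtain a real-linear map $F\mapsto(q,z)$ such that $q$ is real with mean zero, $\norm q+\norm z\le CB\norm F$, and
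\begin{equation}\label{lin}
\re\big(L_b(v_nz_n)+v_nq-v_nF_n\big)=0\qquad\text{for }t\in I_n .
\end{equation}

We next correct $q$ by a constant to obtain a positive periodic solution. For $m\ne0$, the periodic solution of $y''-T^2Q(m)y=f$ satisfies $\norm{T^2Q(m)y}_1\le\norm f_1$, by Kato's inequality. Hence $\norm{y''}_1\le2\norm f_1$, and interpolation gives $|y'|+(1+T|m|)|y|\le C\norm f_1$. The last bound also holds for $m=0$ if $f$ and $y$ have mean zero. Let $\langle\cdot\rangle$ denote the mean over a period cell. For small $\norm q$, the contraction principle in the norm $\sum e^{a|m|}\sup|\hat\psi(m)|$ gives a real periodic $\psi$ of mean zero with
\[
L_b\psi=-(q+E)(1+\psi),\qquad E=-\langle q\psi\rangle .
\]
Moreover $\norm\psi_{C^1}\le C\norm q$, $E(0)=0$, and $|E(q)-E(q')|\le C(\norm q+\norm{q'})\norm{q-q'}$.

Define, for $t\in I_n$,
\[
\mathcal N(F)_n=-E-(q+E)z_n-v_n^{-1}\sum_{n'=n\pm1}[\partial_t^2,\chi_{n'}]\big(v_{n'}(1+z_{n'})\big).
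\]
The three terms have norms at most $C|E|$, $C(\norm q+|E|)\norm z$ and $C\cE(1+\norm z)$. The second is bilinear and the third is affine. Therefore $\norm{\mathcal N(0)}\le C_1\cE$, and $\mathcal N$ has Lipschitz constant at most $CB^2\cE$ on the ball of radius $2C_1\cE$. So $\mathcal N$ has a fixed point in this ball.

Take $V=q+E$ and $h=1+\psi$. On $I_n$ the commutators with $\chi_{n\pm1}$ are supported where $\chi_n=1$. Multiplying \eqref{lin} by $\chi_n$ and summing thus gives $(L_b+V)W=0$ in distributions. Finally, $\hat q(m)$ has degree at most $C'|m|$ and norm $O(e^{-a|m|})$. Hence $V$ is real-analytic, and so are $h$ and $W$.
\end{proof}

\section{High frequencies}

In this section we show that solvability is a question about finitely many pairs $(n,m)$. Call a chain \emph{regular with constant} $C_*>K$ if it has the following two properties.
\begin{itemize}
\item[(R1)] We have $|b'|\le C_*$ and $|f_n'|\le C_*Tk_n|f_n|$. For each $s$, at most $C_*$ modes have $k_n\in[s,2s]$.
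\item[(R2)] Suppose $n\ne n'$, $k_n,k_{n'}\ge C_*$ and $t\in I_n\cap(I_{n'}+2\pi\Z)$. Then $|\lambda_n(t)-\lambda_{n'}(t)|\ge k_n/C_*$. If $n-n'$ is even, then also $|k_n-k_{n'}|\ge k_n/C_*$.
\end{itemize}

\begin{theorem}\label{high}
For a regular chain there is $R$, depending only on $K,H,C_*$, such that:
\begin{itemize}
\item[(i)] if $k_n\ge R(1+|m|^2)$, then $P_{n,m}z=F$ has a solution, linear in $F$, with $[z]_n\le\norm F_1$;
\item[(ii)] if $|m|\ge R$, then {\rm(S2)} holds for $m$ with $B=10$ and $\deg q\le RT|m|$.
\end{itemize}
\end{theorem}

\subsection{Moment conditions}
Let $r^2=Q(\zeta_n+m)$, and let $\mathcal W=e_r'e_{-r}-e_re_{-r}'$. Variation of parameters solves $P_{n,m}z=F$ by
\begin{equation}\label{vp}
f_nz=\mathcal W^{-1}(e_r\Psi_--e_{-r}\Psi_+),\qquad \Psi_\pm'=g_\pm F,\qquad g_\pm=e_{\pm r}f_n .
\end{equation}
Suppose that \eqref{wkb} holds and $|r|\ge ck_n$. Since $\mathcal W\approx2Tre_re_{-r}$,
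\begin{equation}\label{vpest}
|\Psi_\pm|\le C|g_\pm|\norm F_1\quad\Longrightarrow\quad T|r||z|+|z'|\le C\norm F_1 .
\end{equation}
The next lemma says when such primitives exist.

\begin{lemma}\label{hump}
Let $\phi$ be real-analytic on a compact interval, with $|\phi''|\le Cw^{-2}$. Let $g$ be continuous with $|g|\simeq e^\phi$. There are finitely many nonoverlapping intervals of length at least $w$, called humps, with the following properties. There are none if $\phi$ is monotone.
\begin{itemize}
\item[(a)] On each hump, $\phi$ attains its maximum $\phi_*$ at an interior point, and $\phi\le\phi_*-cw^2(\phi')^2$.
\item[(b)] If $gF$ has integral zero over each hump, then it has a primitive $\Psi$, linear in $F$, with $|\Psi|\le C|g|\norm F_1$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\phi$ is monotone, integrate from an endpoint where it is least. Otherwise let $S$ be a maximal $w$-separated set of local minimum points of $\phi$, endpoints being allowed. The humps are the intervals between consecutive points of $S$. Moving uphill from a point $t$ of a hump, we reach a zero of $\phi'$ inside the hump and gain at least $\phi'(t)^2/(2\sup|\phi''|)$. This proves (a).

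In (b), take the primitive vanishing on $S$. From any $t$, move downhill to a local minimum $s'$, and choose $s\in S$ with $|s-s'|<w$. If $s\ne s'$, there is a critical point between them, so $\phi$ varies by at most $C$ there. Hence $\phi\le\phi(t)+C$ between $s$ and $t$, and (b) follows.
\end{proof}

Fix $m\ne0$, and suppose the equations in (S2) have been reduced to the moment conditions in (b), with a common $w$. For each hump, restrict $g$ to it, normalize so that $\max|g|=1$, and extend by zero to $\R/2\pi\Z$. Conjugate the functions that come from $-m$, and list all the resulting functions as $g_\nu$. The conditions become $\int g_\nu q=\int g_\nu F_\nu$, where $F_\nu$ is the corresponding $F_n^+$ or $\overline{F_n^-}$.

Suppose that for every $G=\sum c_\nu g_\nu$ with $\max|c_\nu|=1$,
\begin{equation}\label{dual}
\Big|\int Gq\Big|\ge\delta\quad\text{for some $q$ with }\norm q_1=1\text{ and }\deg q\le D .
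\end{equation}
By finite-dimensional duality there are $q_\nu$ of degree at most $D$, biorthogonal to the $g_\nu$, with $\norm{q_\nu}_1\le1/\delta$. Then $q=\sum q_\nu\int g_\nu F_\nu$ satisfies all the conditions. The humps of one function do not overlap, so
\begin{equation}\label{cost}
\norm q_1\le2\delta^{-1}\sum\norm{F_n^\pm}_1 ,
\end{equation}
where the sum is over the equations that have humps.

In both of our applications the number of these equations is bounded, and so $|G|\le C$. To verify \eqref{dual} we may assume $c_1=1$. Since humps have length at least $w$, there is an interval $U$ of length $cw$ that lies in the hump of $g_1$, is within distance $w$ of its maximum point, and contains no endpoint of any hump. On $U$ we have $|g_1|\ge c$. We will find a point in the middle half of $U$ where $G$ is not small. We then take for $q$ the Jackson kernel centered there. It is nonnegative, has integral $1$ and degree at most $D$, and its first absolute moment is $O(1/D)$.

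\subsection{Proof of Theorem \ref{high}}
Constants depend only on $K,H,C_*$. We choose $\epsilon_0$ small, then $C_0$, $k_*$ and $R$ large, in this order. Write $\zeta=\zeta_n+m$.

\textbf{Step 1: Equations without conditions.}
Suppose $k_n<k_*$ and $|m|\ge R$. By \eqref{wkb} and (R1), both $|g_\pm|$ are monotone, so we can take $|\Psi_\pm|\le|g_\pm|\norm F_1$. Then \eqref{vp} gives $|z|\le C\norm F_1/(T|m|)$ and $|z'|\le3\norm F_1$. Hence $[z]_n\le4\norm F_1$.

From now on $k_n\ge k_*$. It suffices to obtain
\begin{equation}\label{goal}
k_n|z|+|z'|\le C\norm F_1,
\end{equation}
because this gives $[z]_n\le Ck_*^{-1/8}\norm F_1\le\norm F_1$.

If $|\zeta|\le k_n/8$, prescribe zero Cauchy data at the endpoint where $|f_n|$ is least. Since $|Q(\zeta)|\le k_n^2/16$, the quantity $Tk_n|f|/4+|f'|$ grows at exponential rate at most $Tk_n/4$ along solutions of \eqref{ode}. On the other hand $|\lambda_n|\ge k_n/2$. Duhamel's formula gives \eqref{goal}.

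If $|\zeta|>k_n/8$, choose $r$ so that $\re r$ has the sign of $n$, and put $\mu=r-p_n$. Then $|g_-|$ is monotone and, up to a constant factor,
\begin{equation}\label{gplus}
g_+=(rp_n)^{-1/2}e^{T\int\mu}\big(1+O(k_n^{-1})\big).
\end{equation}
If $\re\mu$ does not change sign on $I_n$, then \eqref{vpest} gives \eqref{goal}. Otherwise we call $(n,m)$ \emph{resonant}.

\textbf{Step 2: Resonant pairs.}
Let $(m_\parallel,m_\perp,b_\parallel)$ be $(m_1,m_2,1)$ for even $n$ and $(m_2,m_1,b)$ for odd $n$. Put $\um=\min\{|m_1|,|m_2|\}$. At a zero of $\re\mu$, \eqref{ellipse} and \eqref{rates} give
\[
m_\perp^2\simeq-m_\parallel(2k_n+m_\parallel).
\]
If both sides vanished, $Q(\zeta)$ would equal $Q(\zeta_n)$ or its conjugate, and $\re\mu$ would vanish identically. So $-m_\parallel$ and $2k_n+m_\parallel$ are positive multiples of $1/H$. It follows that
\begin{equation}\label{res}
m_\parallel<0,\qquad |m|^2\simeq k_n|m_\parallel|,\qquad ck_n\le m_\perp^2\le Ck_n\um,\qquad c|m|\le k_n\le C|m|^2 .
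\end{equation}
The last inequality proves (i). With (R1), it also shows that boundedly many modes are resonant with a given $m$.

Next, expanding $r^2-p_n^2=Q(\zeta)-Q(\zeta_n)$ gives
\begin{equation}\label{mu}
2p_n\mu+\mu^2=Q(m)+2k_nb_\parallel m_\parallel-2iKbm_2 .
\end{equation}
The right side and its derivative are $O(m_\perp^2)$. The left side is $(r+p_n)\mu$, where $|r+p_n|\simeq k_n$. Hence
\[
|\mu|+|\mu'|\le C\um,\qquad|\im\mu|\le C.
\]
If $T\um\le C_0$, then $|g_+|$ is comparable to a constant, and \eqref{goal} holds without conditions. So assume $T\um>C_0$. Apply Lemma \ref{hump} to $g_+$, with $\phi=T\int\re\mu$ and $w=(T\um)^{-1/2}$. Under the resulting moment conditions \eqref{goal} holds. On each hump,
\begin{equation}\label{gauss}
|g_\nu|\le C\exp\big(-cT(\re\mu)^2/\um\big).
\end{equation}

\textbf{Step 3: Independence.}
Let $|m|\ge R$, and let $G$ and $U$ be as above. Call $g_\nu$ \emph{active} if its hump contains $U$ and $|\re\mu|\le\epsilon_0\um$ somewhere on $U$. Since $w\le C_0^{-1/2}$, the function $g_1$ is active, and every active function has $|\re\mu|\le2\epsilon_0\um$ throughout $U$. By \eqref{gauss}, the other functions contribute at most $Ce^{-c\epsilon_0^2T\um}$ to $G$ on $U$.

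For an active function, the real part of \eqref{mu} gives, on $U$,
\[
k_n=\big(1+O(\epsilon_0+k_n^{-1})\big)\frac{Q(m)}{2b_\parallel|m_\parallel|}.
\]
By (R2), this determines $n$ once its parity is known. The sign of $\pm m$ is determined by \eqref{res}. So at most one function of each parity is active. If all resonant modes have the same parity, then $|G|\ge c$ on $U$, for $C_0$ large.

Suppose instead that both parities occur. Then \eqref{res} gives $\um\ge c|m|^{1/2}$, so the inactive functions contribute $O(1/|m|)$. If $g_1$ is the only active function, again $|G|\ge c$ on $U$. Otherwise let $g_2$ be the second one, and let $n,n'$ be the two modes. By \eqref{res}, $\min\{k_n,k_{n'}\}\simeq|m|$. The imaginary part of \eqref{mu} reads
\[
(\lambda_n+\re\mu)\im\mu=-Kbm_2-\re\mu\,\im p_n .
\]
Thus $\im\mu=-(1+O(\epsilon_0))Kbm_2/\lambda_n$ on $U$. This formula is unchanged when $m$ is replaced by $-m$ and $\mu$ by $\bar\mu$. By (R2), its values for $g_1$ and $g_2$ differ by an amount comparable to $|m_2|/|m|$, throughout $U$.

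Take two points in the middle half of $U$ at distance $cT^{-1}\um^{-1/2}$. The factors in \eqref{gplus} other than the exponential have argument $O(1/|m|)$. So between these points the argument of $g_2/g_1$ changes by an angle of size between $c\um^{1/2}/|m|$ and $C\um^{-1/2}\le1$. Consequently $|1+c_2g_2/g_1|\ge c\um^{1/2}/|m|$ at one of them.

In every case we have found $t$ in the middle half of $U$ with
\[
|G(t)|\ge c\max\big\{|m|^{-3/4},\ \um^{1/2}/|m|\big\}.
\]
Let $\widetilde G$ be $G$ with the error factors in \eqref{gplus} deleted. Then $|G-\widetilde G|\le C/|m|$. By \eqref{gauss}, $|\widetilde G'|\le CT\um^{1/2}$ on $U$. As $\widetilde G$ is bounded, $|\widetilde G(t+s)-\widetilde G(t)|\le CT\um^{1/2}|s|$ for all $s$. The Jackson kernel now gives \eqref{dual} with $D=RT|m|$ and $\delta=c|m|^{-3/4}$. By \eqref{cost} and \eqref{res},
\[
\norm q_1\le C|m|^{-1/8}\sup k_n^{7/8}\norm{F_n^\pm}_1\le\sup k_n^{7/8}\norm{F_n^\pm}_1 .
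\]
Solving the equations with right sides $F_n^+-q$ and $F_n^--\bar q$ proves (ii). \qed

\section{Low frequencies}

We now build a chain with $b$ close to $1$, which we call the slow chain, and prove that it is solvable for large $T$. Constants in this section depend only on $K$.

\subsection{The slow chain}
Let $\rho=(2/(K+1))^{1/2}$, and put
\[
b_\infty=1-\rho^2\sin^2t,\qquad b=b_\infty+\frac{\rho\cos t}{KT},\qquad f_0=e^{TK\rho\cos t},\qquad p_0=\lambda_0=K\rho\sin t .
\]
Then $f_0'=-Tp_0f_0$, and $f_0$ solves \eqref{ode} with $\zeta=\zeta_0$ on all of $\R$. The minimum of $b_\infty$ is $(K-1)/(K+1)$. Put $\xi=1+1/K$, and fix $\beta$ with
\[
\xi<\beta<\Big(\frac{K+1}{K-1}\Big)^{1/2}<\xi^2 .
\]

For even $n\ge0$ let $k_{n+2}=\lfloor\xi k_n\rfloor$. Define $k_{-2},k_{-4},\dots$ by the same rule, except that at one sufficiently late step $\xi$ is replaced by $\xi^{1/2}$. Both sequences are strictly increasing, and $k_{\pm2j}\sim c_\pm\xi^j$ with $c_\pm>0$ and $c_+/c_-\notin\xi^\Z$.

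For odd $n$ let $n^\flat=n-\operatorname{sgn}n$. Let $k_n$ be a point of $H^{-1}\Z$ nearest to $(\beta^2k_{n^\flat}^2-K^2)^{1/2}$, and put $\tilde k_n=(k_n^2+K^2)^{1/2}$. These numbers also increase strictly with $|n|$ on each side. Fix $H$ so large that all the ratios $\tilde k_n/k_{n^\flat}$ lie in a compact subinterval of $(\xi,(\min b_\infty)^{-1/2})$. The ratios tend to $\beta$. Hence $|k_n-k_{n'}|\ge ck_n$ for distinct modes of the same parity with $k_n,k_{n'}$ large.

The set of numbers $k_n^2/\tilde k_{n'}^2$, with $n$ even and $n'$ odd, has countable closure. Choose $a_1<\pi/2$ close to $\pi/2$ and $a_2<\pi$ close to $\pi$, with $b_\infty(a_1)$ and $b_\infty(a_2)$ outside this closure. Set
\[
t_{2j}=j\pi+a_1,\qquad t_{2j+1}=j\pi+a_2,\qquad t_{-j-1}=-t_j\qquad(j\ge0).
\]
Let all $\eta_n$ equal a small constant $\eta$. Then $|I_n|\le\pi$, and $I_n$ avoids $\pi\Z$ for odd $n$. We claim that for large $T$,
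\begin{align}
\lambda_n-\lambda_{n+1}&\ge ck_n\quad\text{on }O_n,\label{drop}\\
|\lambda_n-\lambda_{n'}|&\ge ck_n\quad\text{on }I_n\cap(I_{n'}+2\pi\Z),\quad n\ne n'.\label{sep}
\end{align}
It suffices to check this with $b_\infty$ in place of $b$. Then $\lambda_n^2+b_\infty K^2$ equals $k_n^2$ for even $n$, including $n=0$, and $b_\infty\tilde k_n^2$ for odd $n$. For even $n\ge0$ our choices give $b_\infty(a_1)\tilde k_{n+1}^2\le(1-c)k_n^2$ and $k_{n+2}^2\le(1-c)b_\infty(a_2)\tilde k_{n+1}^2$. This proves \eqref{drop} for $n\ge0$, and the negative side is the same after reflection.

Since $|\lambda_n|\simeq k_n$ for $n\ne0$, \eqref{sep} is clear when $\lambda_n\lambda_{n'}\le0$. Otherwise $n$ and $n'$ are both nonnegative or both nonpositive. If they have the same parity, \eqref{sep} follows from the geometric growth of the $k_n$. If not, the time in question is within $2\eta$ of $\pm a_1$ or $\pm a_2$ modulo $\pi$, and \eqref{sep} follows from the choice of $a_1,a_2$.

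By \eqref{wkb}, the solutions $e_{-p_n}$ have no zeros for large $T$. After normalization they complete a chain, which is regular with a constant independent of $T$. By \eqref{drop},
\begin{equation}\label{over}
|f_n'|\le CTk_n|f_n|\ \text{ on }I_n,\qquad \big(\ln|f_n/f_{n+1}|\big)'\le-cTk_n\ \text{ on }O_n .
\end{equation}
Since $k_{n+1}\simeq k_n$, for every $a\in(0,1]$ and large $T$ we get
\begin{equation}\label{err}
\cE\le\sum_nCTk_n^2e^{Ck_n-cTk_n}\le e^{-cT}.
\end{equation}

\subsection{Solvability}

\begin{lemma}\label{low}
For large $T$, the slow chain is solvable with constant $CT$.
\end{lemma}

\begin{proof}
By Theorem \ref{high}, we need only treat the finitely many pairs with $|m|<R$ and $k_n<R(1+R^2)$. Once $q$ has been chosen for these, part (i) of that theorem solves the equations of the remaining modes.

We have $(K-1)^2<b_\infty K^2\le K^2$, with equality only on $\pi\Z$. So $Q(\zeta_n+m)$ stays away from zero on $I_n$, unless $n$ is even and $\zeta_n+m=(\pm K,-iK)$. Apart from this exception, either $|\re r|\ge c$, or $r$ is purely imaginary with $|r|\ge c$. In both cases \eqref{wkb} holds with errors $O(1/T)$. In the second case one integrates by parts in Duhamel's formula for $U_-$, using that $b''$ is bounded. We apply Lemma \ref{hump} to both $g_\pm$, with $\mu=\pm r-p_n$, $\phi=T\int\re\mu$ and $w=T^{-1/2}$, and then use \eqref{vpest}. If $n\ne0$ and $Q(\zeta_n+m)=Q(\zeta_n)$, then $\mu$ is $0$ or $-2p_n$, and there are no humps. In particular (S1) holds.

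In the exceptional case $Q(\zeta_n+m)=Q(\zeta_0)$. If $n\ne0$, let $s_0$ be the endpoint of $I_n$ farthest from $0$, and take
\[
(f_nz)(t)=\int_t^{s_0}\Big(f_0(t)f_0(s)\int_t^sf_0^{-2}\Big)f_n(s)F(s)\,ds .
\]
The bracket has modulus at most $\pi\exp(T\int|p_0|)$, with the integral taken between $t$ and $s$. Since $|p_0|\le|\lambda_n|$, we get $T|z|+|z'|\le CT\norm F_1$, without conditions. If $n=0$, only $m=(-2K,0)$ occurs in (S1) and (S2). The equation is then $(f_0^2z')'=f_0^2F$, and we apply Lemma \ref{hump} to $g=f_0^2$, with $\mu=-2p_0$.

It remains to prove \eqref{dual} for each $m\ne0$, with $\delta=c$ and $D=T^2$. Up to an error $O(1/T)$, the function $G$ has derivative $O(T)$ on $U$. So it suffices to show that $|G|\ge c$ somewhere in the middle half of $U$.

If this fails, there are $T\to\infty$ and functions $G$ tending to zero uniformly on the middle half of $U$. Let $t_T$ be the midpoint of $U$. Along a subsequence $t_T\to t_\infty$, and each of the boundedly many humps containing $U$ gives a limit
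\[
c_\nu g_\nu(t_T+s/T)\to d_\nu e^{\mu_\nu s}\qquad(s\in\R).
\]
Here $\mu_\nu$ is the limiting value of $\mu$ or $\bar\mu$ at $t_\infty$, and $d_1\ne0$. As $T|U|\to\infty$, the limits are bounded on $\R$ and their sum is zero. Hence two of them have the same exponent $i\tau$, with $\tau$ real.

Consider such a hump, belonging to the pair $(n,\varsigma m)$ with $\varsigma=\pm1$. In the limit $\mu=i\varsigma\tau$, and \eqref{mu} holds for all $n$, including $n=0$. Its imaginary and real parts give
\begin{equation}\label{limit}
\tau\lambda_n=-Kbm_2,\qquad \tau^2+Q(m)=-2\varsigma\big(k_nb_\parallel m_\parallel+\tau\im p_n\big).
\end{equation}
Suppose the two humps have the same mode $n$. The second identity determines $\varsigma$, and then $p_n+i\varsigma\tau$ determines the root. So they are humps of the same function that both contain $U$, which is impossible.

Suppose their modes differ. Then \eqref{sep} and the first identity give $\tau=m_2=0$. The second identity now shows, for each of the two modes, that $n$ is even and $\varsigma m_1=-2k_n$. Thus $Q(\zeta_n+\varsigma m)=Q(\zeta_n)$. This allows a hump only for $n=0$, so the modes coincide, a contradiction.
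\end{proof}

\section{Dependence on the Lipschitz constant}

The frequencies of the slow chain grow at a fixed exponential rate in $t$. We now make the rate as large as we like, without changing $K$ or $T$.

\begin{lemma}\label{fast}
There are $c,C>0$, depending only on $K$, with the following property. For every multiple $T\ge C$ of $H$ and every $\Gamma\ge C$, there is a chain with coefficient $\tilde b$ such that
\[
|\tilde b-b|\le1/K,\qquad|\tilde b'|\le5\Gamma .
\]
It is solvable with constant $CT$, and $\cE\le e^{-cT}$ for some $a\in(0,1]$. Moreover $|f_n/f_{n+1}|$ decreases on $O_n$, and $k_ne^{-\Gamma t/10}$ has a positive lower bound for $n>0$ and $t\in I_n$.
\end{lemma}

\begin{proof}
For a large integer $J$ put $\tilde b=b\exp(2\Gamma J^{-1}\cos Jt)$. Then $|\tilde b'|\le5\Gamma$, and $\tilde b\to b$ uniformly as $J\to\infty$.

\textbf{Step 1: Changing the coefficient.}
Keep the $t_n,\eta_n,k_n$ of the slow chain. Let $\tilde f_n$ be the solutions for $\tilde b$, with $\tilde f_0'(0)=0$. We have
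\[
\sup_n\sup_{I_n}k_n^{-1}\big|\tilde f_n'/\tilde f_n-f_n'/f_n\big|\to0\qquad\text{as }J\to\infty .
\]
Indeed, each term tends to zero by continuous dependence, and for large $|n|$ it is at most $o(1)+C_\Gamma/k_n$ by \eqref{wkb}. So for large $J$ we obtain a chain for which \eqref{over} and \eqref{err} hold with constants depending only on $K$. It is regular with a constant that depends on $\Gamma$ but not on $J$. Let $R_1$ be the number given by Theorem \ref{high}.

Consider the finitely many pairs with $|m|<R_1$ and $k_n<R_1(1+R_1^2)$. For these, the new and old operators $P_{n,m}$ differ by first order operators whose coefficients tend to zero uniformly. By Lemma \ref{low} and a Neumann series, (S1) and (S2), restricted to these pairs, hold for large $J$ with twice the old constant. Theorem \ref{high} handles all other pairs. So the chain is solvable with constant $CT$, where $C$ depends only on $K$. Fix such a $J$, with $\Gamma/J$ small. From now on $\lambda_n$ and $f_n$ refer to $\tilde b$.

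\textbf{Step 2: Changing the high modes.}
Let $n_*=4j$ be large. Put $t_*=2\pi j\in I_{n_*}$ and $k_*=k_{n_*}$. Keep $t_n,\eta_n$ for $n<n_*$ and $k_n$ for $n\le n_*$. For $n\ge n_*$ set
\[
t_n=t_*+(n-n_*+1)\pi/J,\qquad\eta_n=1/(100J).
\]
Choose $k_{n+1}$ recursively in its lattice so that
\[
\frac\Gamma{4J}\le\ln\frac{\lambda_n(t_n)}{\lambda_{n+1}(t_n)}\le\frac\Gamma{2J},\qquad\Big|\ln\frac{k_{n+1}}{k_{n'}}\Big|\ge\frac\Gamma{20J},
\]
for all $n'<0$ with the parity of $n+1$. This is possible for large $k_*$, because at most one such $n'$ restricts the choice. On $O_n$ we have $\ln(\lambda_n/\lambda_{n+1})\ge\Gamma/(8J)$.

For odd $n>n_*$, $\cos Jt$ rises from $-1$ to $1$ on $[t_{n-1},t_n]$, so $\ln\lambda_n$ gains at least $(2\Gamma-C)/J$ there. For even $n$ it varies by $O(k_n^{-2})$. Two transitions lose at most $\Gamma/J$ together. Hence, for $t_*\le t\le t'$ with $t\in I_n$ and $t'\in I_{n'}$,
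\begin{equation}\label{growth}
\ln\frac{\lambda_{n'}(t')}{\lambda_n(t)}\ge\frac\Gamma{10}(t'-t)-\frac{C\Gamma}J .
\end{equation}
In particular the $k_n$ stay large, and they grow as the lemma asserts.

We claim that the new chain is regular, with a constant independent of $n_*$. Property (R1) follows from \eqref{wkb} and \eqref{growth}. In (R2) we need only consider $n<n'$ with $n'\ge n_*$. If $n<0$, the rates have opposite signs, and the frequencies are separated by construction.

Let $n>0$, $t\in I_n$, $t'\in I_{n'}$ and $t'-t\in2\pi\Z$. If $t=t'$, the modes are consecutive, and this case was treated above. Otherwise $t'\ge t+2\pi$, and we show that $\lambda_{n'}(t')\ge(1+c)\lambda_n(t)$. For $t\ge t_*$ this follows from \eqref{growth}. For $t_*-\pi<t<t_*$ we have $\lambda_n(t)\le2k_*$ and $\lambda_{n'}(t')\ge e^{\Gamma/4}k_*$. For $t\le t_*-\pi$ we have $n\le n_*-2$, so $\lambda_n(t)\le(1-c)k_*$ because $\beta<\xi^2$, while $\lambda_{n'}(t')\ge e^{-C\Gamma/J}k_*$. By \eqref{rates}, the separation of the rates also separates the frequencies when the parities agree. This proves the claim.

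Let $R_2$ be the number given by Theorem \ref{high} for this regularity constant. Take $n_*$ so large that $k_n\ge R_2(1+R_2^2)$ for all $n\ge n_*$. For $|m|\ge R_2$ use part (ii) of that theorem. For $|m|<R_2$ use Step 1 for the modes $n<n_*$, and then part (i) for the others. Thus the new chain is solvable with constant $CT$, with $C$ still depending only on $K$.

Finally, the new overlaps contribute at most $C'\sum_{n\ge n_*}k_n^2e^{Cak_n-c'k_n}$ to $\cE$, where $c',C'$ are independent of $n_*$ and $a$. Choose $a$ so that $Ca\le c'/2$, and increase $n_*$. This makes the contribution as small as we wish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entire}]
Choose $K$ large in terms of $\Lambda$ and $\min\{\gamma,1\}$. Then choose $T$ so large that Lemma \ref{glue} applies, with $\norm{h-1}_{C^1}\le1/K$, to the slow chain and to all the chains of Lemma \ref{fast}. This is possible because $B\le CT$ and $\cE\le e^{-cT}$.

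Take any one of these chains, and write $b$ for its coefficient. With $A_0=\operatorname{diag}(1,b(t),1)$,
\[
\nabla\cdot\big(h^2A_0\nabla(W/h)\big)=hL_bW-WL_bh=0,
\]
and $W(0)>0$. For $d>3$, extend $A_0$ by the identity and let everything be independent of the extra variables. Put $A(y)=\Lambda^{1/2}(h^2A_0)(2\pi y)$, and let $u(y)$ be a small positive multiple of $(W/h)(2\pi y)$. Then $A$ is real-analytic and satisfies \eqref{ell} and \eqref{per}. Its Lipschitz constant is at most an absolute constant times $1/K$ for the slow chain, and times $\Gamma$ for the others.

The function equal to $|f_n|$ on $[t_{n-1},t_n]$ is continuous, and it dominates both modes on each overlap. By \eqref{wkb}, its logarithmic derivative is $-(1+o(1))T\lambda_n$ as $|n|\to\infty$. This gives \eqref{decay} with $\kappa=2\pi TK$. We have $\omega=2\ln\xi$ for the slow chain and $\omega=\pi\Gamma/5$ for the others.

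If $\gamma\ge1$, then $K$ and $T$ depend only on $\Lambda$. Use Lemma \ref{fast} with $\Gamma=c\gamma$ when $\gamma$ exceeds a constant depending on $\Lambda$. Use the slow chain for all other $\gamma$.
\end{proof}

\section{Proof of Theorem \ref{main}}

It remains to prove the lower bounds. To produce a zero of high order we need a quantitative Runge theorem for the operator $L=L_b+V$ just constructed. We use the standard duality argument (compare \cite{RS}), and the fact that $x_1$ is a limiting Carleman weight for $L_b$ in the sense of \cite{DKSU}. In the next lemma constants may depend on $L$.

For a function $Y$ on $\R^3$, let $\mathcal JY$ be the vector of derivatives $\partial^\sigma Y(0)$ with $|\sigma|\le\ell$ and $\sigma_3\le1$. If $LY=0$ near the origin and $\mathcal JY=0$, the equation shows that all derivatives of order at most $\ell$ vanish there. By interior analyticity, solutions in a fixed ball $B_\rho$ satisfy
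\begin{equation}\label{jet}
|\mathcal JY|\le(C\ell)^\ell\norm Y_{B_\rho}.
\end{equation}

\begin{lemma}\label{runge}
Let $S\ge10$ and $\ell\ge2$. For every vector $\mathbf a$ there is a solution of $LY=0$ in $B_S\subset\R^3$ with $\mathcal JY=\mathbf a$ and
\[
\norm Y_{B_S}\le\exp\big(CS(S+\ell\ln\ell)\big)|\mathbf a| .
\]
\end{lemma}

\begin{proof}
Put $\tau=C_1(S+\ell\ln\ell)$ with $C_1$ large. Let $|\mathbf a|=1$ and $\Theta(Y)=\mathbf a\cdot\mathcal JY$. By duality it suffices to show that $\Theta$ has norm at least $e^{-\tau S}$ on the space of solutions in $L^2(B_S)$. Suppose not. Then $\Theta(Y)=\int fY$ on this space, for some $f$ vanishing outside $B_S$ with $\norm f_{B_S}\le e^{-\tau S}$.

Since $LY=h^{-1}\nabla\cdot(h^2A_0\nabla(Y/h))$, the Dirichlet inverse $\mathcal G$ of $L$ in $B_{2S}$ exists. It is symmetric, with norm at most $CS^2$ on $L^2$. Define a distribution by $\varphi_0(\psi)=\Theta(\mathcal G\psi)$, so that $L\varphi_0=\Theta$. For a small fixed $\rho$, \eqref{jet} gives
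\[
\norm{\varphi_0}_{B_{2S}\setminus B_\rho}\le M:=S^2(C\ell)^\ell .
\]
If $\psi$ is supported outside $\overline B_S$, then $\mathcal G\psi$ is a solution in $B_S$. Hence $\varphi=\varphi_0-\mathcal Gf$ vanishes outside $\overline B_S$.

We have $e^{\tau x_1}L_be^{-\tau x_1}=L_b+\tau^2-2\tau\partial_1$, and $L_b+\tau^2$ is symmetric and commutes with $\partial_1$. So for $\psi\in H^2$ supported in $\overline B_S$,
\[
\norm{e^{\tau x_1}L_b\psi}_{\R^3}\ge2\tau\norm{\partial_1(e^{\tau x_1}\psi)}_{\R^3}\ge(\tau/S)\norm{e^{\tau x_1}\psi}_{\R^3}.
\]
For large $C_1$ this absorbs $V$ and gives $\norm{e^{\tau x_1}\psi}_{\R^3}\le\norm{e^{\tau x_1}L\psi}_{\R^3}$. Apply it to $\psi=\chi(x_1)\varphi$, where $\chi=0$ for $x_1\le1$ and $\chi=1$ for $x_1\ge2$. With Caccioppoli's inequality for the commutator,
\[
e^{3\tau}\norm\varphi_{\{x_1>3\}}\le CMe^{2\tau}+e^{\tau S}\norm f_{B_S}.
\]
Thus $\norm{\varphi_0}_{B_1((4,0,0))}\le CMe^{-\tau}$. A bounded chain of three-ball inequalities gives $\norm{\varphi_0}_{B_{4\rho}\setminus B_{2\rho}}\le CMe^{-c\tau}$.

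The polynomial Cauchy data on $\{t=0\}$ specified by $\mathbf a$ are bounded on the unit polydisc, uniformly in $\ell$. If $\rho$ is small, the Cauchy--Kovalevskaya theorem gives a solution $Y$ in $B_{4\rho}$ with $\mathcal JY=\mathbf a$ and $\norm Y_{C^1}\le C$. Take $\chi\in C_c^\infty(B_{4\rho})$ equal to $1$ on $B_{2\rho}$. Then
\[
1=\Theta(\chi Y)=\int\varphi_0\,[L,\chi]Y\le CMe^{-c\tau},
\]
which is false for large $C_1$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{main}\,(i)]
Take $A$ and $u$ from Theorem \ref{entire}, and put $\theta'=(\theta+\theta^2)/2$. Given a large $N$, let
\[
j=\Big\lfloor\frac{\theta'\ln N}{3\kappa}\Big\rfloor,\qquad R=\frac j{\theta'},\qquad\e=\frac1R,\qquad u_\e(x)=u(X+Rx),
\]
where $X=(0,0,j,0,\dots,0)\in\Z^d$. Then $\cL_\e(u_\e)=0$. The ball $B_{\theta R}(X)$ contains $B_1$, and the third coordinate is at least $(\theta'-\theta^2)R$ on $B_{\theta^2R}(X)$. Let $\alpha=(\theta'-\theta^2)\omega/(12\kappa)$. For large $N$, \eqref{decay} gives
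\begin{equation}\label{final}
\int_{B_1}u_\e^2\le CN^{2/3},\qquad\int_{B_\theta}u_\e^2\ge R^{-d}\int_{B_1}u^2,\qquad\sup_{B_{\theta^2}}|u_\e|\le\exp(-N^{3\alpha}).
\end{equation}
So \eqref{hyp} holds, and \eqref{concl} with $r=\theta$ forces $D(N)\ge\exp(N^\alpha)$. If $\gamma\ge1$, then $\alpha\ge c\gamma$, with $c$ depending only on $\Lambda$ and $\theta$.

For the vanishing order, let $\ell=\lceil N^\alpha\rceil$, $S=4\pi R$ and $W_j(x,t)=W(x,t+2\pi j)$. By \eqref{jet} and \eqref{final}, $|\mathcal JW_j|\le(C\ell)^\ell\exp(-N^{3\alpha})$. Since $S\le C\ln N$, Lemma \ref{runge} gives a solution $Y$ in $B_S$ with $\mathcal JY=\mathcal JW_j$ and $\norm Y_{B_S}\le\exp(-N^{2\alpha})$. Replace $W_j$ by $W_j-Y$ in the definition of $u_\e$. The new function is a solution in $B_2$, and it vanishes at the origin to order at least $\ell$. It satisfies the first two bounds in \eqref{final} up to a factor $2$. Hence it is nonzero and satisfies \eqref{hyp}.
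\end{proof}

\end{document}
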